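\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{fmt}{First Main Theorem}
\newtheorem*{cgk}{Second Main Theorem of Carlson, Griffiths and King}
\newtheorem*{main}{Main Theorem}
\newtheorem*{siu}{Siu's bigness criterion}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}

\title{\bf Holomorphic maps of corank one intersecting\\
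an arbitrary normal crossing divisor of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Griffiths' conjecture, up to a constant depending only on the dimension, for maps of corank one. Let $X$ be a projective manifold of dimension $n$, let $A$ be very ample, and let $D$ be any simple normal crossing divisor. Every algebraically nondegenerate meromorphic map $f\colon\C^l\dashrightarrow X$ of rank $n-1$ satisfies
\[
T_f(r,K_X+D)\leq C_n\big(N_f^{[1]}(r,D)+T_f(r,A)\big)
\]
outside a set of radii of finite measure. For such maps, the estimate of Huynh, Vu and Xie therefore holds for {\sl every} smooth hypersurface of high degree in $\PP^n(\C)$. The main step is an inequality of Bogomolov type along a transcendental leaf of a foliation of arbitrary rank and with arbitrary singularities.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} Nevanlinna theory, Second Main Theorem, Griffiths' conjecture, foliation, algebraic degeneracy

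\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32H30, 32Q45, 32S65, 14C20

\section{Introduction and the main result}

Write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and let $\mathbf{M}_r$ denote the mean value on the sphere $\{\|z\|=r\}\subset\C^l$. The \textsl{order function} of a current $\Theta=dd^c\varphi$ on $\C^l$ is
\[
T_\Theta(r):=\tfrac12(\mathbf{M}_r\varphi-\mathbf{M}_1\varphi).
\]
Let $f\colon\C^l\dashrightarrow X$ be a meromorphic map into a projective manifold of dimension $n$. Its \textsl{rank} is the generic rank of $df$. It is \textsl{algebraically nondegenerate} if its image is Zariski dense. For a hermitian line bundle $L$, put $T_f(r,L):=T_{f^*c_1(L)}(r)$. For an effective divisor $D$ not containing the image, the \textsl{counting function} $N_f(r,D)$ is the order function of $f^*D$, and the \textsl{$1$-truncated counting function} $N_f^{[1]}(r,D)$ is that of the reduced divisor $(f^*D)_{\rm red}$. The symbol $\|$ marks an estimate valid for all $r$ outside a set of finite Lebesgue measure. Our reference for Nevanlinna theory is \cite{NW}.

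\begin{fmt}
One has $N_f(r,D)\leq T_f(r,\OO(D))+O(1)$.
\end{fmt}

A lower bound for the counting function is known in complete generality when $f$ has the largest possible rank \cite{CG,GK}.

\begin{cgk}
Let $D\subset X$ be a simple normal crossing divisor and let $A$ be ample. If $f$ has rank $n$, then
\[
T_f(r,K_X+D)\leq N_f^{[1]}(r,D)+O\big(\log T_f(r,A)+\log r\big)\quad\|.
\]
\end{cgk}

Griffiths' conjecture, in its truncated form \cite[\S4.10]{NW}, predicts the same estimate with error term $\epsilon\,T_f(r,A)$ for algebraically nondegenerate maps of any rank. The proof in rank $n$ rests on the Jacobian of $f$, and gives nothing as soon as the rank drops by one.

For a single hypersurface $D\subset\PP^n(\C)$, Huynh, Vu and Xie \cite{HVX} proved that $T_f(r)\leq N_f^{[1]}(r,D)$, up to a small error term, for all algebraically nondegenerate entire curves, provided that $D$ is {\em generic} of degree at least $15(5n+1)n^n$. Brotbek and Deng \cite{BD} treated general hypersurfaces in any projective manifold, and Pacienza and Rousseau \cite{PR} developed jet differentials for maps from $\C^l$. Genericity serves to control the common zeros of jet differentials. For a given $D$, these differentials only provide differential equations, and one is left with maps tangent to a foliation.

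On surfaces, such maps were studied by McQuillan \cite{McQ} and Brunella \cite{Bru}. Very recently, Guo, Hou and Xie \cite{GHX1,GHX2} settled the Green--Griffiths--Lang conjecture and Griffiths' conjecture for $n=2$. These proofs depend on the reduction of singularities of foliations by curves. For $n\geq3$, we know of no Second Main Theorem for the order function which applies to every smooth hypersurface of high degree and to all nondegenerate maps of a given rank smaller than $n$. We obtain one for the rank $n-1$.

\begin{main}
For every $n\geq2$ there is a constant $C_n$ with the following property. Let $X$ be a projective manifold of dimension $n$, let $A$ be a very ample line bundle, and let $D\subset X$ be a simple normal crossing divisor, possibly empty. If $f\colon\C^l\dashrightarrow X$ is an algebraically nondegenerate meromorphic map of rank $n-1$, then
\[
T_f(r,K_X+D)\leq C_n\big(N_f^{[1]}(r,D)+T_f(r,A)\big)\quad\|.
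\]
\end{main}

Nothing is assumed on the growth of $f$. Taking $A=\OO(1)$ gives the following.

\begin{cor}
Let $d\geq n+3+2C_n$.
\begin{itemize}
\item[(a)] For every simple normal crossing divisor $D\subset\PP^n(\C)$ of degree $d$ and every algebraically nondegenerate $f\colon\C^l\dashrightarrow\PP^n(\C)$ of rank $n-1$,
\[
T_f(r)\leq\frac{C_n}{d-n-1-C_n}\,N_f^{[1]}(r,D)\leq N_f^{[1]}(r,D)\quad\|.
\]
In particular, $f$ cannot omit $D$.
\item[(b)] For every smooth hypersurface $X\subset\PP^{n+1}(\C)$ of degree $d$, all meromorphic maps $\C^l\dashrightarrow X$ of rank $n-1$ are algebraically degenerate.
\end{itemize}
\end{cor}

The Main Theorem falls short of Griffiths' conjecture in two ways. The constants are not the conjectured ones, so that for $n=2$ it is weaker than \cite{GHX2}. For $n\geq3$ it does not cover entire curves.

A short argument with $2$-jets reduces the problem to maps onto a leaf of a foliation, on a variety of dimension at most $2n-1$ (Section \ref{s:jets}). The substance of the paper is the treatment of these leaves, Theorem \ref{key}. Its algebraic model is Miyaoka's refinement \cite{Miy} of Bogomolov's lemma \cite{Bog}: if a curve $C$ on a surface is invariant for a line bundle $R\subset\Omega^1$, then $R+aC$ is not big for $0\leq a\leq 1$. A transcendental leaf lies on no algebraic surface. We replace the surface by a family of algebraic curves $\Gamma_z\ni f(z)$, which have high contact with the leaf and move slowly with $z$. We replace the intersection number by a plurisuperharmonic function of $z$. The singularities of the foliation are never examined.

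\section{Heights and reduced representations}

Fix a meromorphic map $f$ from $\C^l$ to a projective space which is not rational, and let $T(r)$ be its order function. Then $T(r)/\log r\to\infty$. Call $r$ \textsl{good} if $T(r+1/T(r))\leq2T(r)$. By Borel's lemma, the other radii form a set of finite measure. Let $\MM$ be the field generated over $\C$ by the affine coordinates of $f$ and all their partial derivatives. By the logarithmic derivative Lemma \cite{Vit}, every nonzero $\phi\in\MM$ satisfies, for $s'>s$ large,
\begin{equation}\label{ldl}
\mathbf{M}_s\log^+\Big\|\frac{d\phi}{\phi}\Big\|\leq C\log\frac{s'T(s')}{s'-s},
\qquad
T_\phi(s)\leq C\Big(T(s')+\log\frac{s'}{s'-s}\Big).
\end{equation}

For a reduced representation $G=(G_0,\dots,G_N)$ of a meromorphic map, with $G_0\not\equiv0$, put
\[
[G]:=\log\frac{\|G\|^2}{|G_0|^2},\qquad
\rho_G(z):=\sup\big\{\rho\leq1:\ \|G(z')\|\leq2\|G(z)\|\text{ for }\|z'-z\|\leq\rho\big\}.
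\]

\begin{lem}\label{rep}
Every sequence of good radii tending to infinity has a subsequence $(r_j)$ such that every map with affine coordinates in $\MM$ has a reduced representation $G$ with $\mathbf{M}_{r_j}\log(1/\rho_G)=o(T(r_j))$.
\end{lem}

\begin{proof}
We follow Skoda's method \cite{Sko}. Put $\epsilon_j=1/(10T(r_j))$. Let $\epsilon(s)$ be a smooth function, with bounded first and second derivatives, equal to $\epsilon_j$ for $|s-r_j|\leq1$, equal to $1/3$ at distance $\geq2$ from all $r_j$, and monotone in between. Put $\Lambda(s)=\log\big(sT(s+3\epsilon(s))/\epsilon(s)\big)$. Since $T$ is convex in $\log s$, we have
\[
\Lambda(s)\leq\Big(C_{j-1}+C\log\frac{T(r_j)}{\log r_j}\Big)\log s\qquad(3\leq s\leq r_j+4\epsilon_j),
\]
where $C_{j-1}$ depends only on the previous radii. So, if the subsequence is sparse enough, there is a function
$\chi(s)=C+\sum_jc_j\log^+\big(s/(r_{j-1}+3\epsilon_{j-1})\big)$, with $c_j\geq0$, such that $\chi\geq\Lambda$ and $\chi(r_j+3\epsilon_j)=o(T(r_j))$.

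Take any reduced representation $G'$, put $\varphi=\log\|G'\|^2$, and let $\varphi_1(z)$ be a smooth radial average of $\varphi$ on the ball of centre $z$ and radius $\epsilon(\|z\|)$. This operation fixes pluriharmonic functions. Hence, by \eqref{ldl}, both $|dd^c\varphi_1|$ and the $L^1$ norm of $\varphi-\varphi_1$ are $O(e^{C\chi(s)})$ on the ball of radius $s$. The Poincar\'e lemma and H\"ormander's estimate give $\varphi_2$ with $dd^c\varphi_2=dd^c\varphi_1$ and $\int|\varphi_2|^2e^{-C'\chi}<\infty$. Choose $G$ with $\log\|G\|^2=\varphi-\varphi_1+\varphi_2$. For every nonzero component, $u=\log|G_i|$ then has $L^1$ norm $e^{o(T(r_j))}$ on the ball of radius $r_j+3\epsilon_j$.

Let $\mu$ be the Riesz measure of $u$ on the ball of radius $r_j+2\epsilon_j$, and let $I(z)=\int\|z-\zeta\|^{3/2-2l}d\mu(\zeta)$. Then $\mathbf{M}_{r_j}I\leq e^{o(T(r_j))}$. Let $\|z\|=r_j$ and let $\delta$ be the distance from $z$ to the zeros of $G_i$. If $\delta\leq\epsilon_j$, Lelong's inequality gives $\delta^{-1/2}\leq CI(z)$. By the Riesz decomposition, $|\nabla u|\leq e^{o(T(r_j))}(1+I(z))^2$ within distance $\min(\delta,\epsilon_j)/2$ of $z$. So $u$ oscillates by at most $\log 2$ on a ball of radius $e^{-o(T(r_j))}(1+I(z))^{-2}$ around $z$. The concavity of the logarithm finishes the proof.
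\end{proof}

From now on we fix such a sequence and a nonprincipal ultrafilter on it. All reduced representations are chosen as in Lemma \ref{rep}.

The \textsl{height} of a nonzero vector of meromorphic functions is $h:=\lim T_g(r_j)/T(r_j)$, where $g$ is the associated map to projective space. For a finite dimensional $\C$-space of functions we use a basis, and for a subspace over the field of meromorphic functions we use its Pl\"ucker vector. A function $\phi\in\MM$ is \textsl{small} if $h(1,\phi)=0$. By \eqref{ldl}, small functions form a field stable under differentiation. Cauchy's estimates give:
\begin{equation}\label{hom}
\parbox{0.86\textwidth}{\em a vector whose entries are forms of degree $N$, with small coefficients, in the components of $G$ and their partial derivatives has height at most $N\,h(G)$.}
\end{equation}

If $g$ is an algebraically nondegenerate map of finite height into a projective variety, we put $h(B):=\lim T_g(r_j,B)/T(r_j)$ for $\Q$-Cartier divisors $B$. We write $B\leq B'$ when $B'-B$ is pseudoeffective. This implies $h(B)\leq h(B')$, by the First Main Theorem. We shall use the following result \cite[Th.~2.2.15]{Laz}.

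\begin{siu}
Let $B$ be nef and $L$ be nef and big on a projective variety of dimension $m$. If $B\cdot L^{m-1}\leq c\,L^m$, then $B\leq cm\,L$.
\end{siu}

\begin{lem}\label{jensen}
Let $U\subset\C^l$ be the complement of a proper analytic subset. Let $\Theta,\Theta'$ be closed positive $(1,1)$-currents on $\C^l$, with $\Theta$ having no mass outside $U$. Suppose that $F\in L^1_{\rm loc}(U)$ satisfies
\[
dd^cF\leq\Theta'-\Theta,\qquad F\geq-\sum_i\big(c_i[G^i]+C\log(1/\rho_{G^i})\big)-C
\]
for finitely many representations $G^i$ and constants $c_i\geq0$. Then $T_\Theta\leq T_{\Theta'}+\sum c_iT_{G^i}+o(T)$ along $(r_j)$.
\end{lem}

\begin{proof}
Let $\varphi'$ be a potential of $\Theta'$. The function $\varphi'-F+\sum c_i\log|G^i_0|^2$ is plurisubharmonic on $U$. It is locally bounded above outside the common zeros of each $G^i$, which have codimension at least two. So it extends to a plurisubharmonic function on $\C^l$, whose $dd^c$ dominates $\Theta$. Take spherical means.
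\end{proof}

The next lemma supplies the coefficients of our auxiliary polynomials. It combines the idea of Steinmetz's lemma \cite{Ste} with Xiao's volume of a curve class \cite{Xiao}. Let $K\subset\MM$ be a finitely generated field of transcendence degree $n'\geq1$. Fix a smooth projective model of $K$ in a projective space. For a finite dimensional $\C$-subspace $W\subset K$, let $\deg W$ be the degree of the moving part of the corresponding linear system.

\begin{lem}\label{folner}
Let $\epsilon>0$ and $h_\epsilon:=h+\epsilon\deg$. For every large $x$ there is $W\subset K$ with $h_\epsilon(W)\leq x$ such that
\[
\dim W'\leq2\cdot5^{n'}n'!\,\dim W\qquad\text{for all }W'\subset K\text{ with }h_\epsilon(W')\leq4x.
\]
\end{lem}

\begin{proof}
The function $h_\epsilon$ is additive under products of spaces. Put $\vol W=\lim_j\dim(W^j)/j^{n'}$, and let $v$ be the supremum of $\vol W/h_\epsilon(W)^{n'}$ for $\dim W\geq2$. Since $\dim W\leq(1+\deg W)^{n'}$, we have $0<v<\infty$. Let $W_0$ define a birational map. A linearly nondegenerate variety has degree greater than its codimension, so for large $x$,
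\[
\dim W'\leq\dim(W'W_0)\leq n'!\vol(W'W_0)+n'\leq n'!\,v\,(5x)^{n'}.
\]
Take for $W$ a power of a nearly extremal space, with $h_\epsilon(W)\leq x$ and $\dim W\geq vx^{n'}/2$.
\end{proof}

\section{Jets along the leaves of a foliation}

For a finitely generated field $\C\subset K\subset\MM$, let $\rk K$ be the dimension of the span of $dK$ in $\MM^l$. We say that $K$ is \textsl{foliated} if it is stable under the derivations $\partial/\partial y_i$, where $(y_i)$ is a maximal analytically independent family in $K$. This does not depend on the family. These derivations define a foliation on any model of $K$, and the map from $\C^l$ to the model sends a neighbourhood of a general point onto an open subset of a leaf.

Given a foliated field $K$, we define a chain
\[
K=K_0\supset K_1\supset\dots\supset\C.
\]
Among the subfields $K'\subset K_i$ with $\trdeg(K_i/K')>0$, consider those which maximize the \textsl{slope}
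\[
\frac{\rk K_i-\rk K'}{\trdeg(K_i/K')},
\]
and choose one for which the denominator is minimal. Let $K_{i+1}$ consist of all $\phi\in K_i$ with $d\phi$ in the span of $dK'$. By maximality, replacing $K'$ by $K_{i+1}$ changes neither the numerator $p_i\geq1$ nor the denominator $m_i$. The field $K_{i+1}$ is foliated and algebraically closed in $K_i$. Comparing $K_{i+1}$ with $K_{i+2}$ shows that
\[
1\geq p_0/m_0\geq p_1/m_1\geq\cdots.
\]

Fix a step $i$ with $p:=p_i<m:=m_i$. Let $Y\to Y^+$ be a morphism of smooth projective models of $K_i\supset K_{i+1}$, and let $Y_x$ be the fibre through $x$. The leaves cut out a foliation of rank $p$ on the general fibre. Let $H$ be very ample on $Y$, and put $V:=H^m\cdot Y_x$.

Near a general point $x$, take coordinates $(t,w)\in\C^p\times\C^{m-p}$ on $Y_x$, centred at $x$, in which the leaf of $x$ is $\{w=0\}$. Fix an integer $k\geq2$. Give weight $1/k$ to each $t_i$ and weight $1$ to each $w_j$. Let $\fa_s$ be the ideal of germs of weighted order at least $s$. It is independent of the coordinates, it has multiplicity $k^ps^m$ for $s\in\mathbb{N}$, and its colength is asymptotic to $k^ps^m/m!$.

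\begin{pro}\label{interp}
For every large $k$ there is a rational number $\tau$ with
\[
2^{-m-2}\leq\tau\,(k^p/V)^{1/m}\leq1
\]
such that $H^0(Y_x,NH)\to\OO_{Y_x,x}/\fa_{\tau N}$ is onto, for very general $x$ and all large and divisible $N$.
\end{pro}

\begin{proof}
We adapt the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL} and of Hwang and Keum \cite{HK}. For rational $\sigma>0$, let $B_x(\sigma)\subset Y_x$ be the common zero set of the sections of $NH$ lying in $\fa_{\sigma N}$, for all $N$. Choose a rational $\tau_0$ with $1/2\leq\tau_0(k^p/V)^{1/m}<1$. A dimension count gives $B_x(\tau_0)\neq Y_x$.

It suffices to show that $x$ is isolated in $B_x(2^{-m}\tau_0)$. Indeed, on the blow-up of $\fa_1$, with exceptional divisor $E$, the class $H-2^{-m}\tau_0E$ is then nef. So $H-\tau E$ is ample for $\tau=2^{-m-1}\tau_0$, and Serre's vanishing theorem applies.

Suppose that $x$ is not isolated. Then for some $\sigma=2^{-j}\tau_0$ with $1\leq j\leq m$, the sets $B_x(\sigma)\subset B_x(2\sigma)$ have the same dimension $e$ at $x$, and $0<e<m$. There is an irreducible variety $R\subset Y\times_{Y^+}Y$, containing the diagonal, whose very general fibre $R_x$ has pure dimension $e$ and lies in $B_x(\sigma)$. The components of $R_x$ through $x$ are components of $B_x(2\sigma)$. Let $\zeta(x)$ be the Chow point of their union. Then $\zeta$ is a rational map on $Y$.

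Take $N$ large and divisible. Let $s(x,y)$ be a section of $NH$ in $y$, depending holomorphically on $x$, of order at least $2\sigma N$ at $y=x$. Use coordinates $(t,w)$ in which all plaques are $\{w={\rm const}\}$. A derivative of $s$ in $x$ of weight at most $\sigma N$ still has order at least $\sigma N$. Hence
\begin{equation}\label{diff}
\text{all derivatives of $s$ in $x$ of weight at most $\sigma N$ vanish on $R$.}
\end{equation}

Let $\varrho$ be the dimension of the span of the fields $\partial/\partial t_i$, in the variable $x$, in the normal space to $R$ at a general point. Since $R$ dominates the second factor, $\varrho$ of these fields and $m-e-\varrho$ of the $\partial/\partial w_j$ form a basis of the normal space. Restrict \eqref{diff} to the corresponding transversal, as in Faltings' product theorem \cite{Fal}. We find that the ideal generated by all such $s$ has multiplicity at least $(\sigma N)^{m-e}k^\varrho$ along $R$. By B\'ezout's inequality, this multiplicity is at most $N^{m-e}V$. As $\sigma$ is comparable to $k^{-p/m}$, for large $k$ we get $\varrho\leq p(m-e)/m$, that is,
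\[
p-\varrho\geq pe/m.
\]

Thus, for fixed $y$, the set $\{x:(x,y)\in R\}$ meets the plaque of $x$ in dimension at least $pe/m$. This holds at a general point of $R$, hence at every point where the plaques are defined, in particular at general points of the diagonal. So, near such a point, the set of pairs $(x,y)\in R$ lying in one plaque has a component $R'$ which contains the diagonal and has general fibres $R'_x$ of dimension at least $pe/m$.

Through a very general point $(x,y)\in R'$ passes the graph of a local biholomorphism $\iota$, contained in $R'$. It preserves the plaques, and therefore the weighted order. By \eqref{diff}, $s(x',\iota(x''))$ has order at least $\sigma N$ in $x'-x''$. So $s(x,\cdot)$ has order at least $\sigma N$ at $y$, and
\[
R_y\subset B_y(\sigma)\subset B_x(2\sigma).
\]
For $y$ near $x$, this leaves finitely many possibilities for $\zeta(y)$. Hence $\zeta$ is constant on the germ of $R'_x$ at $x$.

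The subfield $K'=K_{i+1}(\zeta)$ therefore satisfies $\rk K_i-\rk K'\geq pe/m$. Since $x$ lies on the cycle $\zeta(x)$, we also have $\trdeg(K_i/K')\leq e<m$. This contradicts the choice of $K_{i+1}$.
\end{proof}

Let $E_i\subset\MM^l$ be the span of $dK_i$. When $h(E_i)=0$, the vector fields on $\C^l$ annihilating $K_i$ have a basis with small coefficients, of the form $\partial/\partial z_a+\sum_{b}c_{ab}\,\partial/\partial z_b$, where $a$ and $b$ run over complementary sets of indices. These fields commute. We call them a \textsl{small frame} over $K_i$.

\begin{lem}\label{small}
Suppose that $p_i<m_i$ or that $K_i=\C$.
\begin{itemize}
\item[(a)] One has $h(E_i)=0$.
\item[(b)] Let $j\leq i$ and let $Z$ be a projective model of $K_j$, with a very ample divisor $H$. Let $\pi\colon\mathcal{X}\to Y$, with $\mathcal X\subset Y\times Z$, be the flat family of closures of the fibres of $Z$ over a suitable smooth model $Y$ of $K_i$. If the fibres have dimension $c$ and degree $d$, then
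\[
h\big(\pi_*(H^{c+1})\big)\leq(c+1)\,d\,h(H).
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) We use descending induction. Let $\xi$ be a small frame over $K_{i+1}$. It identifies $E_i/E_{i+1}$ with a $p$-dimensional space $\bar E$ of linear forms in the time variables of its flow. It suffices to prove $h(\bar E)=0$.

Let $G$ represent the map into the variety $Y$ of Proposition \ref{interp}, embedded by $H$. Expand the monomials of degree $N$ in $G$ along the flow of $\xi$, keeping the terms of degree less than $\nu=k\tau N$. By the proposition, the lowest degree parts of the elements of their span form the space $\bigoplus_{a<\nu}S^a\bar E$. If $n_\nu$ is the dimension of this space, its height is $n_\nu\frac{\nu-1}{p+1}h(\bar E)$. Its nonzero Pl\"ucker coordinates are among those of the span, which has height at most $n_\nu Nh(H)$ by \eqref{hom}. Since $k\tau\to\infty$ with $k$, we get $h(\bar E)=0$.

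(b) Now let $\xi$ be a small frame over $K_i$, and let $G$ represent the map into $Z$. The field of constants of $\xi$ in $K_j$ is $K_i$. Consider the matrix $(\xi^IG^\alpha)$, with $|\alpha|=N$ and $I$ arbitrary. Its kernel is defined over $K_j$, because $K_j$ is foliated, and it is stable under $\xi$. So the kernel is defined over $K_i$, and consists of the forms of degree $N$ vanishing on the generic fibre of $\pi$. By \eqref{hom}, applied to the rows,
\[
h\big(\det\pi_*\OO(NH)\big)\leq\rk\pi_*\OO(NH)\cdot Nh(H)
\]
for large $N$. Compare the leading terms in the Grothendieck--Riemann--Roch formula.
\end{proof}

\section{Second Main Theorem for a logarithmic one-form}

\begin{thm}\label{key}
Let $Z$ be a projective manifold, and let $g\colon\C^l\dashrightarrow Z$ be algebraically nondegenerate, with $K=g^*\C(Z)$ a foliated subfield of $\MM$. Let $\Delta$ be a simple normal crossing divisor and let $P,M$ be nef divisors on $Z$. If there is
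\[
0\neq\theta\in H^0\big(Z,\Omega^1_Z(\log\Delta)\otimes\OO(M-P)\big)\qquad\text{with}\qquad g^*\theta=0,
\]
then $h(P)\leq C\,h(M)$, where $C$ depends only on $\dim Z$.
\end{thm}

The theorem applies in particular to any nondegenerate entire curve tangent to a foliation by curves. For $M=0$, it is related to the work of Pereira, Rousseau and Touzet \cite{PRT}, where $\theta$ is integrable. Here $\theta$ need not be integrable.

In this section, $\lesssim$ denotes an inequality up to a factor depending only on $\dim Z$. Constants named $C$ may depend on everything except the point $z\in\C^l$.

\subsection{Reduction to one step of the chain}

We may assume that not all elements of $K$ are small. Add the same small ample $\Q$-divisor to $P$ and to $M$. Then multiply $\theta$ by a much smaller positive rational power of the equation of $\Delta$, and add the corresponding multiple of $\Delta$ to $M$. The heights change arbitrarily little. Now $P$ and $M$ are ample, and $\theta$ becomes holomorphic on a smooth generically finite cover of $Z$.

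Fix a rational number $\kappa$, large in terms of $\dim Z$, and put $L_0:=M+\kappa^{-2}P$. It suffices to prove
\begin{equation}\label{goal}
h(P)\lesssim\kappa\,h(L_0),
\end{equation}
since the term $\kappa^{-1}h(P)$ on the right can be absorbed.

Let $i$ be the largest index such that $\theta$ is, up to a factor, a $K$-linear combination of differentials of elements of $K_i$. Since $g^*\theta=0$, we have $p_i<m_i$. We use the notation $Y\to Y^+$, $p$, $m$ of the previous section for this step. Choose $Y$ so that the closures of the general fibres of $Z\dashrightarrow Y$ belong to a flat family $\pi\colon\mathcal{X}\to Y$. Let $c$ be their dimension and $d$ their $L_0$-degree. For a divisor $B$ on $Z$, put $\bar B:=\pi_*(B\cdot L_0^c)/d$, which is nef if $B$ is. Let $L$ be the sum of $(\dim Y)\bar L_0$ and of a small ample $\Q$-divisor. By Lemma \ref{small},
\[
h(\bar M)\leq h(L)\lesssim h(L_0).
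\]

Put $L_1=\kappa L+\bar P$ and $a_j=L_0^{c+j}\cdot\pi^*L_1^{\dim Y-j}$. Then $a_1\leq a_0/\kappa$, so $a_j\leq a_0\kappa^{-j}$ by the Khovanskii--Teissier inequalities. We claim that
\[
P\cdot L_0^{c+j-1}\cdot\pi^*L_1^{\dim Y-j}\leq a_0\qquad(j\geq0,\ c+j\geq1).
\]
For $j=0$, this holds because the coefficients of $\theta$ show that $M-P$ is effective on a general fibre. For $j=1$ it follows from $\bar P\leq L_1$, and for $j\geq2$ from $P\leq\kappa^2L_0$. By Siu's criterion, applied to $L_0+\pi^*L_1$,
\begin{equation}\label{descent}
h(P)\lesssim\kappa\,h(L_0)+h(\bar P).
\end{equation}

Cut $\mathcal{X}$ by $c$ general members of high multiples of $L_0$. We get a variety $Y^\sharp$, finite and flat over $Y$, whose general fibre over $Y^+$ is irreducible. The norms of $P$ and $M$, divided by the degree of $Y^\sharp\to Y$, are $\bar P$ and $\bar M$. By Siu's criterion, $L_0\leq L$ on $Y^\sharp$. By the choice of $i$, the form $\theta$ is nonzero on the general fibre of $Y^\sharp\to Y^+$.

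Since $K_i$ is foliated, $\theta$ is a combination, with rational coefficients, of twisted holomorphic $1$-forms $\theta_j$ on $Y$ which vanish on the leaves. Choose a section $\sigma\neq0$ of an ample line bundle on $Y$ whose products with these coefficients are bounded on $Y^\sharp$. Replace $\theta$ by $\sigma^\eta\theta$, for a small rational $\eta>0$, and increase $M$ and $\bar M$ accordingly. On $Y^\sharp$ we still have
\begin{equation}\label{sizes}
P\leq\kappa^2L,\qquad M\leq2L.
\end{equation}
Give $P$ and $M$ smooth metrics with semipositive curvature forms $\omega_P$, $\omega_M$. Let $\beta=i\theta\wedge\bar\theta$ be the semipositive $(1,1)$-form defined with these metrics. Let $\beta_0$ be the same form before the last modification, and let $\beta_1=\sum i\theta_j\wedge\bar\theta_j$. Then, as functions on tangent vectors,
\begin{equation}\label{holder}
\beta\leq C\beta_0^{1-\eta}\beta_1^{\eta}.
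\end{equation}
In view of \eqref{descent}, it remains to prove
\begin{equation}\label{goal2}
h(\bar P)-h(\bar M)\lesssim\kappa\,h(L).
\end{equation}
This is trivial if $h(L)=0$, so we assume $h(L)>0$.

\subsection{Auxiliary hypersurfaces}

Embed $Y$ by a very ample multiple $H=\mu L$. Let $x(z)\in Y$ be the image of $z$, let $G$ represent this map, and write $Y_z$ for $Y_{x(z)}$. From a small frame over $K_{i+1}$, select $\xi_1,\dots,\xi_p$ which span the tangent space to the leaf in $Y_z$. Let $z_t$ be their flow.

Choose homogeneous polynomial vector fields $\delta_1,\dots,\delta_{m-p}$, of the same degree $b+1$, tangent to the cone over $Y$ and to the fibres over $Y^+$, and generically complementary to the leaves in these fibres. Put
\[
\Phi_z(t,w):=\exp\Big(G_0(z)^{-b}\sum_jw_j\delta_j\Big)\big(G(z_t)\big).
\]
For general $z$, this gives coordinates on $Y_z$ at $x(z)$ in which the leaf is $\{w=0\}$. All these data are fixed before $k$, and the number $\tau$ of Proposition \ref{interp} tends to $0$ as $k\to\infty$.

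\begin{pro}\label{siegel}
Let $k$ be large, let $N$ be large and divisible, and put $S=3m\tau N$. There exist a reduced representation $W$ with $h(W)\leq Nh(H)$, and a vector $Q(z;X)$ of forms of degree $2N$ in $X$, with the following properties.
\begin{itemize}
\item[(a)] The coefficients of $Q$ are $\C$-linear combinations of the functions $\xi^IW_a/W_0$.
\item[(b)] For general $z$, the forms $Q(z;\cdot)$ map $Y_z$ birationally onto its image.
\item[(c)] For general $z$, the ideal $J$ which they generate at $x(z)$ contains $\fa_{S/3}$, and its multiplicity $e$ satisfies $N^mV\lesssim e$.
\end{itemize}
\end{pro}

\begin{proof}
Put $s_0=\tau N$, and take $k$ so large that $bS\leq N$. Let $s=\epsilon_0s_0$, where the rational number $\epsilon_0>0$ will be chosen in terms of $\dim Z$. Let $n_0$ and $n_1$ be the colengths of $\fa_{s_0}$ and $\fa_s$. By Proposition \ref{interp}, there is a space $\mathcal{V}$ of forms of degree $N$, of dimension $n_0$, which maps isomorphically onto $\OO/\fa_{s_0}$ for general $z$.

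Let $y_1,\dots,y_p\in K_i$ be coordinates along the leaves in the fibres, and put $K'=K_i(\xi_ay_{a'})_{a,a'}$. Its transcendence degree is at most $\dim Y+p^2$. Let $W\subset K'$ be given by Lemma \ref{folner}, with $x=Nh(H)$. For $q\in W\otimes\mathcal{V}$, expand $q(z;\Phi_z)$ in monomials in $(t,w)$. Order the monomials by weight, and then lexicographically. We impose the vanishing of the first $n_1$ coefficients one at a time.

Consider the $\C$-space $W'$ of values of one coefficient, on those $q$ for which all earlier coefficients vanish. By \eqref{hom},
\[
h(W')\leq h(W)+(N+bs)h(H).
\]
The functions $y_a$ and the local first integrals give formal coordinates at the generic point which are defined over $K_i$. In lowest weight, the change from these coordinates to $(t,w)$ is linear, with coefficients in $K'$. So, up to a common factor, $W'\subset W\cdot W''$, where $W''\subset K'$ is spanned by functions obtained from fixed ones by $O(N)$ multiplications and fixed derivations. Hence $\deg W'\leq\deg W+C_kN$. Choose $\epsilon$ in Lemma \ref{folner} with $\epsilon C_k\leq h(H)$. Then $h_\epsilon(W')\leq4x$, and so $\dim W'\lesssim\dim W$.

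The solutions thus form a $\C$-space of dimension at least $(n_0-n_2)\dim W$, where $n_2\lesssim n_1\lesssim k^ps^m$. Their span over the field of meromorphic functions has dimension at least $n_0-n_2$, since it projects injectively onto as many coordinates as its dimension. Therefore all but $n_2$ of the monomials of weight less than $s_0$ are initial monomials of elements of this span.

Fix one of the $m$ variables. The number of monomials having weight less than $s_0/2$ in this variable, and less than $s/2m$ in each of the others, is $\gtrsim k^ps_0s^{m-1}$. This exceeds $n_2$ if $\epsilon_0$ is small. So one of them is an initial monomial.

Now replace $W$ by a reduced representation of a basis. We can differentiate a solution by applying $\xi_a$ to its coefficients, or by applying $\delta_j$ in the variable $X$. On the expansions, these operations act as $-\partial/\partial t_a$ and $G_0^b\,\partial/\partial w_j$, plus operators which do not lower the weight. Let $J$ be generated by all derivatives of weight at most $s/2$ of a basis of solutions. Then $J\subset\fa_{s/2}$, so $e\geq k^p(s/2)^m\gtrsim N^mV$. For each variable, $J$ contains an element whose initial monomial is a power of that variable, of weight at most $s_0$. Hence $J\supset\fa_{ms_0}$.

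These derivatives have degree less than $2N$. Multiply them by all monomials of complementary degree, and divide by $W_0$, to obtain $Q$.
\end{proof}

We put
\[
a:=\frac{\kappa}{\mu N},\qquad\fm:=(2S)^mk^p\lesssim N^mV,
\]
and take $k$ so large that, in addition, $4aS\leq\eta$.

\subsection{A plurisuperharmonic function}

The next lemma is a local form of Bogomolov's lemma. The computation is the rank one case of the one used for Higgs bundles \cite{Sim}, together with the identity underlying Demailly's integrability theorem \cite{Dem}.

\begin{lem}\label{vortex}
Let $\Pi$ be a smooth family of compact Riemann surfaces $\Gamma$ over a complex manifold. On the total space, let $\mathcal{B}$ be a hermitian line bundle with curvature form $\omega$, and let $\theta$ be a holomorphic $1$-form with values in $\mathcal{B}^{-1}$. Suppose that $\deg\mathcal{B}>0$ and $\theta\not\equiv0$ on each component of each fibre. Then
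\[
F_0(\Gamma):=\sup_{v\in W^{1,2}(\Gamma)}\int_\Gamma\big(2v\,\omega-dv\wedge d^cv-2e^v\,i\theta\wedge\bar\theta\big)
\]
is smooth, and $dd^cF_0\leq-\Pi_*(\omega^2)$.
\end{lem}

\begin{proof}
Put $\omega_v=\omega+dd^cv$ and $\beta_v=e^vi\theta\wedge\bar\theta$. The functional is concave, and its critical point is given by $\omega_v=\beta_v$ on $\Gamma$. By Kazdan and Warner \cite{KW}, this equation has a unique solution. It is smooth on the total space, by the implicit function theorem.

We may assume that the base is a disc. Locally $\beta_v=e^\varphi i\theta\wedge\bar\theta$, with $\theta$ an ordinary holomorphic form and $dd^c\varphi=\omega_v$. With $\theta'=\partial\theta+\partial\varphi\wedge\theta$, one has
\[
dd^c\beta_v=\omega_v\wedge\beta_v+\tfrac1{2\pi}e^\varphi\,\theta'\wedge\bar\theta'\geq\omega_v\wedge\beta_v.
\]
Since $\beta_v^2=0$, it follows that
\[
dd^cF_0\leq\Pi_*\big(\omega_v^2-\omega^2-2\omega_v\wedge\beta_v\big)=\Pi_*(\omega_v-\beta_v)^2-\Pi_*(\omega^2).
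\]
The real $(1,1)$-form $\omega_v-\beta_v$ vanishes along the fibres, so its square is nonpositive.
\end{proof}

Let $B$ be a smooth projective model of the field generated by $K_i$ and the coefficients of $Q$. We choose it so that these coefficients define a base point free system $L'$, and so that the $Y_z$ form a flat family over $B$. By \eqref{hom}, $h(L')\leq Nh(H)$.

Let $\ZZ$ be a smooth projective variety, generically finite over the main component of $B\times_{Y^+}Y^\sharp$, on which the base ideal of $Q$ defines a divisor $E_Q$. Let $E\leq E_Q$ be the part which dominates $B$ and lies over the point $x$. We choose $\ZZ$ so that $aE$, $P$, $M$ are integral and $\theta$ is holomorphic. Put
\[
\mathcal{L}:=2NH+L',\qquad\mathcal{B}:=P-M+aE.
\]
The system $Q$ defines a morphism on $\ZZ$. Let $\Omega\in c_1(\mathcal{L}-E_Q)$ be the pullback of the Fubini--Study form. We write $\int_\ZZ$ for integration along the fibres of $\ZZ\to B$. This integral, and all integrals and intersection numbers on $\ZZ_z$, are divided by the degree of $\ZZ_z\to Y_z$.

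Let $U\subset\C^l$ be the complement of a proper analytic subset, outside of which all the above data are holomorphic, smooth and generic. Let $\ZZ_U\to U$ be the induced family. On it we have
\begin{equation}\label{tangent}
\theta\in H^0\big(\ZZ_U,\Omega^1_{\ZZ_U}\otimes\mathcal{B}^{-1}\big).
\end{equation}
Indeed, near $E$, the form $\theta$ is a combination of differentials $d\phi$, where $\phi$ is a local first integral on $Y$ vanishing on the plaque of $x(z)$. {\em This plaque does not depend on $z$.} By Proposition \ref{siegel}(c), $\phi$ vanishes on $\ZZ_U$ at least along $3E/S$, and $3/S>a$.

Let $\Gamma\subset\ZZ_z$ be cut out by $m-1$ general linear combinations of the components of $Q$. By Bertini's theorem, $\Gamma$ is smooth and has one component in each component of $\ZZ_z$. On each of them $\theta\not\equiv0$. Moreover $E\cdot\Gamma=e$, so \eqref{sizes} gives
\[
\mathcal{B}\cdot\Gamma\geq ae-2\mu^{-1}(2N)^{m-1}V>0,
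\]
because $\kappa$ is large. The components are permuted by monodromy, so the degree is positive on each.

Choose a smooth metric on $\OO(E)$ over $\ZZ_U$, with curvature form $\omega_E$, such that $\chi:=\log\|s_E\|^2$ equals
\[
\log\|Q(z;X)\|^2-[W]-2N\log\|X\|^2
\]
near $E$. Then $\omega_E\geq-\Omega$ near $E$. Write $u=v-a\chi$, and subtract $\int_\Gamma\chi\,\big(2a(\omega_P-\omega_M)+a^2\omega_E\big)$ from the functional of Lemma \ref{vortex}. The result is
\begin{equation}\label{functional}
\mathcal{F}_\Gamma(u)=2\int_\Gamma u\,(\omega_P-\omega_M)+\int_{\Gamma\setminus E}u\,dd^cu+a\int_{E\cap\Gamma}(u+a\chi)-2\int_\Gamma e^u\beta .
\end{equation}
Where $u$ is not smooth, the second term is understood after integration by parts. Let $F(z)$ be the average of $\sup_u\mathcal{F}_\Gamma(u)$ over the Grassmannian parametrizing the curves $\Gamma$.

\begin{pro}\label{super}
The function $F$ is locally integrable on $U$, and
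\[
dd^cF\leq\Theta_0+2ae\,(\Theta_M-\Theta_P).
\]
Here $\Theta_P$ and $\Theta_M$ are the pullbacks of closed positive currents on $Y$, with continuous potentials, in the classes $\bar P$ and $\bar M$. The current $\Theta_0$ is closed and positive on $\C^l$, and
\[
\lim T_{\Theta_0}(r_j)/T(r_j)\lesssim a^2N^{m+1}V\,h(H).
\]
\end{pro}

\begin{proof}
By \eqref{tangent}, Lemma \ref{vortex} applies outside a proper analytic subset of the product of $U$ and the Grassmannian. Taking $v=0$ shows that $F_0$ is locally bounded below near this subset. The current $\Pi_*(\omega^2)$ is locally a difference of closed positive currents with $L^1$ coefficients. So $F_0$ is locally integrable, and the inequality of the lemma extends across the subset.

Now average over $\Gamma$. Crofton's formula, the Poincar\'e--Lelong formula and $\omega_E\geq-\Omega$ give
\begin{align*}
dd^cF&\leq-\int_\ZZ\Big((\omega_P-\omega_M)^2+2a\,\delta_E\wedge(\omega_P-\omega_M)+a^2\delta_E\wedge\omega_E\Big)\wedge\Omega^{m-1}\\
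&\leq\int_\ZZ\big(2\,\omega_P\wedge\omega_M\wedge\Omega^{m-1}+a^2\delta_E\wedge\Omega^m\big)+2ae\,(\Theta_M-\Theta_P).
\end{align*}
Here $\delta_E$ is the current of integration on $E$, and $\Theta_P$, $\Theta_M$ are the averages of $\omega_P$, $\omega_M$ over the sheets of $Y^\sharp\to Y$.

The last integral is the pullback $\Theta_0$ of a closed positive current on $B$, which is smooth on a Zariski open set. Since $\mathcal{L}$ and $\mathcal{L}-E_Q$ are nef, \eqref{sizes} shows that its class is at most
\[
2a^2\int_\ZZ\mathcal{L}^{m+1}=2a^2\Big((2N)^{m+1}\int_\ZZ H^{m+1}+(m+1)(2N)^mV\,L'\Big).
\]
Its quasi-potential is bounded above, so $T_{\Theta_0}$ is at most the order function of its class, up to $O(1)$. We conclude by Lemma \ref{small}(b), applied to $K_i\supset K_{i+1}$.
\end{proof}

\subsection{A lower bound}

Let $A^\xi$ be a reduced representation of the vector formed by $1$ and the coefficients of the fields $\xi_a$. Put
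\[
\varpi:=1+[A^\xi]+\log\frac1{\rho_G\,\rho_W\,\rho_{A^\xi}},\qquad\nu_0:=[W]+(2N+2Sb)[G].
\]

\begin{pro}\label{lower}
There is a plurisubharmonic function $\mathcal{R}$ on $U$ such that
\[
F\geq3^{m+1}a^2\big(\mathcal{R}-(m+1)\,\fm\,\nu_0\big)-C\varpi.
\]
\end{pro}

\begin{proof}
{\em Step 1: a test function.} Fix $z\in U$. With large constants $C$, put
\[
\ell_0=\log(\|t\|^{2k}+\|w\|^2),\qquad\gamma=b[G]+C\varpi,\qquad\lambda=[W]+2N[G]+C\varpi,
\]
and let $\ell=\ell_0+\gamma$ and $\BB=\{\ell<0\}$. By Cauchy's estimates, $\Phi_z$ is defined on $\{\ell<2k\}$, and there $\|\Phi_z-G(z)\|\leq\epsilon_1\|G(z)\|$ for a fixed small $\epsilon_1$. The induced map $\Phi\colon\BB\to Y_z$ need be neither injective nor \'etale.

Let $\Psi=\log\|Q(z;\Phi_z/G_0(z))\|^2$. Let $\Psi^*$ be defined in the same way from the Taylor polynomial consisting of the terms of weight less than $2S$. Both are at most $\lambda-1$ on $\BB$. Put
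\[
\psi=\max(\Psi-\lambda,\,2S\ell),\qquad\psi^*=\max(\Psi^*-\lambda,\,2S\ell).
\]
These functions are plurisubharmonic and equal to $2S\ell$ near $\partial\BB$. Their Monge--Amp\`ere measures have total mass $\fm$, and mass $e$ at the origin. Cauchy's estimates for the Taylor remainder give $|\psi-\psi^*|\leq C$. By Proposition \ref{siegel}(c), $\psi>S\ell/2$ near the origin. Define
\[
u_0:=\max(\psi,S\ell)-\max(2\psi,S\ell).
\]
Then $0\leq u_0\leq-\psi$, with $u_0=-\psi$ near the origin. The support of $u_0$ lies in $\{S\ell\leq-1\}$, and on it $dd^c\psi=\Phi^*\Omega$.

For $y\in Y_z$, let $u(y)$ be the maximum of $a\,u_0$ on $\Phi^{-1}(y)$, and $0$ if this set is empty. Pull $u$ back to $\ZZ_z$. Near $x(z)$, the maximum is attained on the branch through the origin. So $u+a\chi$ is smooth near $E$, and it is nonnegative on $E$. On a general $\Gamma$, the function $u$ is bounded away from $E$, and outside a finite set it is locally a maximum of finitely many Lipschitz functions. The gradient of a maximum is almost everywhere the gradient of one of its terms. Hence the Dirichlet integral of $u$, and the other integrals below, are bounded by the corresponding integrals over $\BB$.

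We insert $u$ in \eqref{functional} and average over $\Gamma$. This replaces $\int_\Gamma$ by integration against $\Omega^{m-1}$.

\smallskip
{\em Step 2: the first and the last term.} Averaged over the sheets and pulled back to $\BB$, the form $\omega_M$ has a potential $\varphi$ of oscillation at most $C$. The first term is therefore at least
\[
-2a\int_\BB(-\psi)\,dd^c\varphi\wedge(dd^c\psi)^{m-1}\geq-2a\,\fm\operatorname{osc}\varphi\geq-C.
\]

By \eqref{holder}, $e^u\beta\leq C(\beta_0+e^{u/\eta}\beta_1)$. The forms $\beta_0$ and $\beta_1$ are bounded by a K\"ahler form of $\ZZ$, so their integrals are bounded. Rescale $(t,w)$ so that $\BB=\{\|t\|^{2k}+\|w\|^2<1\}$. The forms $\Phi^*\theta_j$ are bounded and their restrictions to $\{w=0\}$ vanish. Hence $\Phi^*\beta_1\leq C(\|w\|^2\|dt\|^2+\|dw\|^2)$. Since $u_0\leq-2S\ell$ and $4aS\leq\eta$, we get
\[
e^{au_0/\eta}\,\Phi^*\beta_1\leq\|w\|^{-1}\Phi^*\beta_1\leq C\,dd^c\big(\|t\|^2+\|w\|\big).
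\]
By the Chern--Levine--Nirenberg inequality, the integral of this form against $(dd^c\psi)^{m-1}$ on the support of $u_0$ is bounded. So the last term is at least $-C$.

\smallskip
{\em Step 3: the second term.} Consider plurisubharmonic functions $\phi$ on $\BB$, zero on the boundary, which are continuous except for an analytic singularity at the origin. Put
\[
\mathcal{E}(\phi):=\int_{\BB\setminus\{0\}}(-\phi)(dd^c\phi)^m.
\]
If $e_\phi$ is the mass at the origin, the usual energy of $\max(\phi,-R)$ is
\begin{equation}\label{trunc}
e_\phi R+\int_{\BB\setminus\{0\}}\min(-\phi,R)\,(dd^c\phi)^m.
\end{equation}
The usual energy decreases when the function increases. For functions of total mass $\fm$, it is $(m+1)\fm$-Lipschitz in the uniform norm. By \eqref{trunc}, $\mathcal{E}$ has the same two properties on functions with a given $e_\phi$.

Put $\psi_1=\max(2\psi,S\ell)$. Then $-dd^cu_0\leq dd^c\psi_1$, and $\psi+\psi_1\geq3\psi$ with equality near the origin. So minus the second term is at most
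\begin{equation}\label{energy}
a^2\int_{\BB\setminus\{0\}}(-\psi)\,dd^c\psi_1\wedge(dd^c\psi)^{m-1}\leq a^2\mathcal{E}(\psi+\psi_1)\leq a^2\mathcal{E}(3\psi)\leq3^{m+1}a^2\mathcal{E}(\psi^*)+C.
\end{equation}

\smallskip
{\em Step 4: dependence on $z$.} We return to the unscaled coordinates. Put $\phi_0=2S\max(\ell_0,0)$ on $\C^m$. For $\phi$ plurisubharmonic, with $\phi-\phi_0$ bounded and constant near infinity, consider the Monge--Amp\`ere energy
\[
\mathbf{E}(\phi)=\sum_{j=0}^m\int_{\C^m}(\phi-\phi_0)\,(dd^c\phi)^j\wedge(dd^c\phi_0)^{m-j}.
\]
It is increasing in $\phi$. If $\phi$ is jointly plurisubharmonic in a parameter and in $(t,w)$, then $\mathbf{E}(\phi)$ is plurisubharmonic in the parameter, since its $dd^c$ is the fibre integral of $(dd^c\phi)^{m+1}$. For $\nu\in\mathbb{R}$, put
\[
\mathcal{R}(z,\nu):=\lim_{R\to\infty}\Big(\mathbf{E}\big(\max(\Psi^*,\,2S\ell_0+\nu,\,-R)\big)+eR\Big).
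\]
By \eqref{trunc}, the limit is decreasing and finite. The coefficients of the Taylor polynomial are holomorphic on $U$, and $\nu_0$ is plurisubharmonic there. So $\mathcal{R}(z):=\mathcal{R}(z,\nu_0(z))$ is plurisubharmonic on $U$.

Take $\nu=\lambda+2S\gamma=\nu_0+C\varpi$. The function $\max(\Psi^*,2S\ell_0+\nu)$ equals $\lambda+\psi^*$ on $\BB$, and $\lambda+2S\ell$ outside $\BB$. Comparing it with $\lambda+2S\max(\ell,0)$, whose energy is $\fm\big((m+1)\lambda+2mS\gamma\big)$, we obtain
\[
\mathcal{E}(\psi^*)=-\mathcal{R}(z,\nu)+\fm\big((m+1)\lambda+2mS\gamma\big)-e\lambda\leq-\mathcal{R}(z)+(m+1)\,\fm\,\nu,
\]
because $\lambda,\gamma\geq0$ and $\nu\geq\nu_0$. Together with \eqref{energy} and Step 2, this proves the proposition.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{key}]
By Propositions \ref{super} and \ref{lower}, Lemma \ref{jensen} applies to $F-3^{m+1}a^2\mathcal{R}$. Since $h(A^\xi)=0$, $h(W)\leq Nh(H)$ and $bS\leq N$, it gives
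\[
ae\big(h(\bar P)-h(\bar M)\big)\lesssim a^2N^{m+1}V\,h(H).
\]
As $e\gtrsim N^mV$ and $aN\,h(H)=\kappa\,h(L)$, this is \eqref{goal2}.
\end{proof}

\section{Existence of the foliation}\label{s:jets}

Let $X$, $A$, $D$, $f$ be as in the Main Theorem. The map $f$ is not rational, because its image is Zariski dense and its rank is less than $n$. We apply the preceding sections with $T(r)=T_f(r,A)$, so that $h(A)=1$, and we put
\[
\bar n:=\lim N_f^{[1]}(r_j,D)/T(r_j).
\]

\begin{lem}\label{nef}
The vector bundle $\Omega^j_X(\log D)\otimes A^{j+1}$ is nef for every $j$.
\end{lem}

\begin{proof}
The weight filtration has graded pieces which are sums of sheaves $\Omega^{j-|I|}_{D_I}\otimes A^{j+1}$, where $D_I$ is an intersection of components of $D$. These sheaves are globally generated. Consider a quotient line bundle on a smooth curve mapping to $X$. It receives a nonzero map from one of the graded pieces, so its degree is nonnegative.
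\end{proof}

Let $X_1$ be the bundle of rank one quotients of $\Omega_X^{n-1}(\log D)$, with tautological class $\OO_1$. It parametrizes hyperplanes $\mathcal{H}\subset T_X(-\log D)$, and $\det\mathcal{H}^*=\OO_1$. Put
\[
P:=K_X+D+(n+2)A,\qquad M:=\OO_1+(n+2)A.
\]
By Lemma \ref{nef}, $P$ is nef and $M$ is ample. The bundle $\mathcal{H}\otimes\OO_1=\bigwedge^{n-2}\mathcal{H}^*$ is a quotient of $\Omega_X^{n-2}(\log D)$, so $\mathcal{H}\otimes M$ is nef. The quotient $T_X(-\log D)/\mathcal{H}$ has class $M-P$. This gives the contact form
\[
\theta\in H^0\big(X_1,\Omega^1_{X_1}(\log D)\otimes\OO(M-P)\big).
\]
The tangent spaces of $f$ define a lift $f_1\colon\C^l\dashrightarrow X_1$ with $f_1^*\theta=0$. This is the place where the rank of $f$ is used.

The kernel $\mathcal{K}$ of $\theta$ is an extension of $\mathcal{H}$ by $T_{X_1/X}=\mathcal{H}^*\otimes\OO(M-P)$. The forms with at most one vertical factor make up a subbundle $\mathcal{S}\subset\bigwedge^{n-1}\mathcal{K}^*$, with
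\begin{equation}\label{ext}
0\longrightarrow\OO_1\longrightarrow\mathcal{S}\longrightarrow\mathcal{H}\otimes\mathcal{H}\otimes\OO(K_X+D)\longrightarrow0.
\end{equation}
Let $X_2$ be the bundle of rank one quotients of $\mathcal{S}$. It has dimension $n^2$. Let $\OO_2$ be its tautological class, and let $D_\infty\in|\OO_2-\OO_1|$ be the divisor defined by \eqref{ext}. The points of $X_2\setminus D_\infty$ are the splittings $\mathcal{H}\to\mathcal{K}$. So the tangent spaces of $f_1$ define a lift $f_2\colon\C^l\dashrightarrow X_2$, with image not in $D_\infty$, and they are determined by $f_2$.

For $j=1,2$, pulling back logarithmic $(n-1)$-forms and taking one coefficient gives a nonzero meromorphic section of $f_j^*\OO_j^{-1}$. It has at most simple poles, on $f^{-1}(D)$, since the pullback of a logarithmic form is logarithmic. Its norm is bounded by a polynomial in the moduli of finitely many logarithmic derivatives of elements of $\MM$. Jensen's formula and \eqref{ldl} give the tautological inequalities
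\begin{equation}\label{taut}
h(\OO_1)\leq\bar n,\qquad h(\OO_2)\leq\bar n.
\end{equation}
Let $Z_j\subset X_j$ be the Zariski closure of the image of $f_j$. The following step is in the spirit of the use of $2$-jets by Demailly and El Goul \cite{DEG}.

\begin{pro}\label{free}
If $\dim Z_2>\dim Z_1$, then $h(P)\leq4n^2(\bar n+n+2)$.
\end{pro}

\begin{proof}
Twist \eqref{ext} by $2M+(n+2)A$. The subbundle becomes $3M$, and the quotient becomes $(\mathcal{H}\otimes M)^{\otimes2}\otimes P$. It follows that
\[
\Lambda:=D_\infty+4M=\OO_2+3M+(n+2)A
\]
is ample, and that $\Lambda-P$ is nef on $D_\infty$. Let $m=\dim Z_2$. Since $P$ and $M$ come from $Z_1$, we have $P\cdot M^{m-1}=0$ on $Z_2$. Therefore, on $Z_2$,
\[
P\cdot\Lambda^{m-1}=\sum_{j=0}^{m-2}P\cdot D_\infty\cdot\Lambda^j(4M)^{m-2-j}\leq\sum_{j=0}^{m-2}D_\infty\cdot\Lambda^{j+1}(4M)^{m-2-j}\leq\Lambda^m.
\]
Siu's criterion gives $P\leq m\Lambda$, and \eqref{taut} gives $h(\Lambda)\leq4(\bar n+n+2)$.
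\end{proof}

\begin{cor}
One has $h(K_X+D)\leq C_n'(\bar n+1)$, where $C_n'$ depends only on $n$. Consequently, the Main Theorem holds with $C_n=C_n'+1$.
\end{cor}

\begin{proof}
Since $h(K_X+D)\leq h(P)$, Proposition \ref{free} allows us to assume that $Z_2\to Z_1$ is generically finite. Then $\dim Z_2\leq2n-1$. Choose $y_1,\dots,y_{n-1}\in f^*\C(X)$ analytically independent. As $f_2$ determines the tangent spaces of $f_1$, the derivations $\partial/\partial y_i$ send $f_1^*\C(Z_1)$ into $f_2^*\C(Z_2)$. The second field is algebraic over the first, so it is stable under these derivations. Thus it is foliated.

Apply Theorem \ref{key} to a logarithmic resolution of $Z_2$ and to the contact form, which is nonzero there because $Z_2$ dominates $X$. With \eqref{taut}, we get
\[
h(P)\leq C\,h(M)\leq C(\bar n+n+2),
\]
where $C$ depends only on $n$. This proves the first assertion.

If the inequality of the Main Theorem failed on a set of radii of infinite measure, it would fail along a sequence of good radii tending to infinity. For the heights defined by a subsequence as in Lemma \ref{rep}, we would have $h(K_X+D)\geq C_n(\bar n+1)$, a contradiction.
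\end{proof}

\end{document}
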